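\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\LL}{\mathbb L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\bits}{\{0,1\}}
\newcommand{\eps}{\epsilon}
\newcommand{\mult}{\mathrm{mult}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\bi}{\mathbf i}
\newcommand{\bz}{\mathbf z}
\title{Multiplicities along Chains of Curves, with an application to\\
Dispersers of Near-Optimal Degree and Polylogarithmic Entropy Loss}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct explicit dispersers whose seed length and output length are both nearly optimal. For sources of length $n$ and min-entropy $k=n-\Delta$, and for any constant error, we obtain the following.
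\begin{enumerate}
\item A disperser with seed length $\log\Delta+\log\log\Delta+O(1)$ that outputs $k-O(\log^5\Delta)$ bits, for every $k$. Seed length $\log\Delta-O(1)$ is necessary. Published constructions with polylogarithmic entropy loss are optimal in the seed length only up to a constant factor.
\item A way to reduce the error of any one-sided error algorithm to $2^{-\Delta}$, with $\Delta+O(\log^5\Delta)$ extra random bits and $O(\Delta\log\Delta)$ repetitions.
\end{enumerate}
The algebraic part of the proof builds on the method of multiplicities of Dvir, Kopparty, Saraf and Sudan. We interpolate one polynomial and carry a lower bound on its multiplicity along three successive curves. The chain ends on the curve $u\mapsto(u,u^{16},u^{16^2},\ldots)$, which has few points of high multiplicity. We do not obtain the same parameters for extractors.
\end{abstract}

\section{Introduction}

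The extended method of multiplicities of Dvir, Kopparty, Saraf and Sudan~\cite{DKSS} bounds the size of a set through a polynomial that vanishes on it to high order. If a curve of low degree meets the set often, the polynomial must vanish to high order along the whole curve. In \cite{DKSS} this gave better mergers, and then extractors that have a seed of $O(\log n)$ bits and lose only a $1/\mathrm{polylog}(n)$ fraction of the entropy.

Behind that work is the question of whether one can explicitly obtain essentially all the entropy of a source with essentially the shortest possible seed. Most applications enumerate the seeds, so a constant factor in the seed length becomes an exponent in the running time. This paper answers the question for dispersers, the one-sided version of extractors, up to lower-order terms in both parameters.

\subsection{Dispersers}

A function $\Gamma:\bits^n\times[D]\to\bits^m$ is a $(k,\eps)$-\emph{disperser} if, for every $S\subseteq\bits^n$ with $|S|\ge2^k$, the image $\Gamma(S\times[D])$ contains more than $(1-\eps)2^m$ strings. We call $D$ the \emph{degree}, $\log D$ the \emph{seed length} and $\Delta=n-k$ the \emph{deficiency}. As in \cite{DKSS}, the \emph{entropy loss} is $k-m$. For constant $\eps$, a random function of degree $O(\Delta)$ is a disperser with no entropy loss~\cite{Sip,RT}. Degree $\Omega(\Delta)$ is necessary, except in the trivial case where $D$ is comparable to $2^m$~\cite{RT}.

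The explicit constructions in the literature approach these two bounds separately. One line of work minimizes the entropy loss. Following Saks, Srinivasan and Zhou~\cite{SSZ}, Ta-Shma~\cite{Ta} obtained loss $\mathrm{polylog}(n)$, and Ta-Shma, Umans and Zuckerman~\cite{TUZ} obtained loss $O(\log n)$. These constructions have degree $n^{O(1)}$, as do the extractors of \cite{GUV,DKSS,TU}.

A second line minimizes the degree. Degree close to linear was obtained by Ta-Shma, Zuckerman and Safra~\cite{TZS} and by Shaltiel and Umans~\cite{SU}, with output length $o(k)$. Zuckerman~\cite{Zuc} obtained degree $O(n)$ when $k=\Omega(n)$, with loss a constant fraction of $k$. Xun and Zuckerman~\cite{XZ} and Cheng and Wu~\cite{CW} obtain degree $O(\Delta^{1+\alpha})$ with loss $O(\Delta)$, for any fixed $\alpha>0$. Our main theorem comes close to both bounds at once.

\begin{theorem}\label{thm:main}
Fix $\eps\in(0,1)$. For all positive integers $n,k$ with $\Delta=n-k\ge2$, there is an explicit $(k,\eps)$-disperser $\Gamma:\bits^n\times[D]\to\bits^m$ with
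\[
D=O(\Delta\log\Delta),\qquad k-m=O(\log^5\Delta).
\]
\end{theorem}

For example, when $k=n/2$ the disperser outputs $n/2-O(\log^5n)$ bits, and its seed is within $\log\log n+O(1)$ bits of the lower bound. Theorem~\ref{thm:tradeoff} gives a more general trade-off.

We do not prove the analogous statement for extractors. Our analysis shows only that some of the seeds succeed on a given source, and an extractor needs most of them to succeed. The extractor that we build as a tool (Theorem~\ref{thm:ext}) has degree $O(n)$, but it outputs only $\Omega(k/\log n)$ bits.

\subsection{Error Reduction}

Suppose an algorithm uses $m$ random bits and has one-sided error at most $1/2$. Walks on expanders reduce the error to $2^{-\Delta}$ with $O(\Delta)$ repetitions and $m+O(\Delta)$ random bits~\cite{AKS}. The dispersers of \cite{Ta,TUZ} bring the coefficient of $\Delta$ in the randomness down to $1$, at the price of polynomially many repetitions. Theorem~\ref{thm:main} gives coefficient $1$ with $O(\Delta\log\Delta)$ repetitions (Corollary~\ref{cor:rp}).

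\subsection{Technique: Multiplicities along chains of curves}

Like the constructions of \cite{SSZ,Ta}, our disperser tries many ways of cutting its input. It extracts a short string from the part after the cut, and uses this string as a seed to extract all the entropy from the part before the cut. To lose little entropy one has to try about $\Delta$ cuts. Extracting from the suffix costs degree $\Omega(\Delta)$ for each of them, so this plan has quadratic degree even with perfect components.

We extract instead from a single dyadic interval that begins at the cut. A counting argument shows that some interval works, and the dyadic intervals have total length only $O(\Delta\log\Delta)$. We then need an extractor whose degree is \emph{linear} in its input length and which works at polylogarithmic entropy. This is where multiplicities are used.

The extractor is built from a condenser. To analyze the condenser we must bound the number of inputs whose output often lies in a small set $T$. We choose a polynomial $P$ that vanishes on the relevant subwords of $T$ to order at least a quarter of its degree. If the ratio of multiplicity to degree is at least $\beta$ at $A$ points of a curve of degree $e$, then it is at least $\beta-e/A$ along the curve. The loss is additive, so we can move on to a new curve and repeat the argument with the same $P$. Each move needs only $A=O(e)$ points, which keeps the number of seeds optimal up to a constant factor.

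Several ingredients come from earlier work. The step along one curve is that of \cite{DKSS}. The analysis of condensers by interpolation is due to Guruswami, Umans and Vadhan~\cite{GUV}, building on Parvaresh and Vardy~\cite{PV}. The link between folding and the Frobenius map is due to Guruswami and Rudra~\cite{GR}. We pass between a large field and a field of constant size by evaluating functions on a curve with many points. This is the device used by Chudnovsky and Chudnovsky~\cite{CC} for multiplication, and in the reverse direction by Cascudo, Cramer, Xing and Yuan~\cite{CCXY}.

\paragraph{Organization of this paper.}
Section~\ref{sec:prelim} gives definitions, quotes known results and proves two lemmas on multiplicities. Section~\ref{sec:cond} constructs the condenser, and Section~\ref{sec:ext} turns it into an extractor of linear degree. Section~\ref{sec:disp} proves Theorem~\ref{thm:main}. Section~\ref{sec:rp} gives the application to error reduction.

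\section{Preliminaries}\label{sec:prelim}

\subsection{Basic definitions and known extractors}

Logarithms are in base $2$, and $[D]=\{1,\ldots,D\}$. A family of functions is \emph{explicit} if it is computable in deterministic time polynomial in the input length. A random variable has min-entropy at least $k$ if no value has probability greater than $2^{-k}$. Closeness of distributions refers to statistical distance. The error $\eps$ is always a constant, and implied constants may depend on it.

\begin{definition}[Extractor]
A function $E:\bits^n\times[D]\to\bits^m$ is a $(k,\eps)$-extractor if $E(X,Y)$ is $\eps$-close to uniform whenever $X$ has min-entropy at least $k$ and $Y$ is uniform on $[D]$ and independent of $X$.
\end{definition}

We use two known constructions.

\begin{theorem}[\cite{Zuc}]\label{thm:zuc}
For all constants $\delta,\eps\in(0,1)$ and all sufficiently large $n$, there is an explicit $(\delta n,\eps)$-extractor on $n$ bits with degree $O(n)$ and output length at least $\delta n/2$.
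\end{theorem}

\begin{theorem}[\cite{RVW}]\label{thm:rvw}
For every constant $\eps\in(0,1)$ and all integers $m\ge1$ and $i\ge0$, there is an explicit $(m,\eps)$-extractor $\bits^{m+i}\times\bits^d\to\bits^m$ with $d=O(\log^3(i+2))$.
\end{theorem}

\subsection{Curves}

Let $\K$ be the algebraic closure of $\F_2$. We regard all finite fields in this paper as subfields of $\K$. A \emph{curve} is smooth, projective and absolutely irreducible. Given a curve $\cX$ with a distinguished point $\infty$, we write $\cL(e)$ for the space of functions that have a pole of order at most $e$ at $\infty$ and no other pole. A nonzero function in $\cL(e)$ has at most $e$ zeros, counted with multiplicity. On the projective line, $\cL(e)$ consists of the polynomials of degree at most $e$.

\begin{fact}\label{fact:curves}
Fix a power of two $v\ge4$ and let $\F=\F_{v^2}$. For every $B=v^i$ with $i\ge1$, there is a curve $\cX$ over $\F$, of genus less than $B$ and with an $\F$-rational point $\infty$, such that the following hold.
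\begin{enumerate}
\item $\cX$ has at least $B(v-1)$ further $\F$-rational points.
\item For every $\ell\ge B$, there is a point of $\cX$ with exactly $\ell$ conjugates over $\F$. Its field of definition is $\F_{|\F|^\ell}$.
\item Take pairwise non-conjugate points other than $\infty$, whose degrees over $\F$ sum to at most $e-2B$. Then evaluation at these points maps the functions in $\cL(e)$ that are defined over $\F$ onto the product of the fields of definition of the points.
\item The points in items 1 and 2, a basis of $\cL(e)$ over $\F$, and the values of the basis at those points can be computed in time polynomial in $B$, $e$ and $|\F|^\ell$.
\end{enumerate}
\end{fact}

These are the curves of Garcia and Stichtenoth~\cite{GS}. Item 2 follows from the Hasse--Weil bound \cite[Corollary 5.2.10]{Sti}, and item 3 follows from the Riemann--Roch theorem. For item 4, bases are computed in \cite{SAKSD} (see also \cite{Hess}). The points are found by trying every value of the first coordinate and solving the defining equations one after another.

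\subsection{Properties of multiplicities}

For $P\in\K[Z_1,\ldots,Z_r]$, the Hasse derivatives $P^{(\bi)}$ are defined by $P(\mathbf Z+\mathbf W)=\sum_{\bi}P^{(\bi)}(\mathbf Z)\mathbf W^{\bi}$. Let $\wt(\bi)$ be the sum of the entries of $\bi$. The multiplicity $\mult(P,\bz)$ is the least $\wt(\bi)$ for which $P^{(\bi)}(\bz)\ne0$.

\begin{fact}[\cite{DKSS}]\label{fact:mult}
Let $\F\subset\K$ be a finite field and let $P\in\K[Z_1,\ldots,Z_r]$.
\begin{enumerate}
\item $\mult(P^{(\bi)},\bz)\ge\mult(P,\bz)-\wt(\bi)$.
\item If $P$ is nonzero and has degree at most $d$, then $\sum_{\bz\in\F^r}\mult(P,\bz)\le d|\F|^{r-1}$.
\item If $T\subseteq\F^r$ and $\binom{M+r-1}{r}|T|<\binom{d+r}{r}$, then some nonzero polynomial over $\F$ of degree at most $d$ has multiplicity at least $M$ at every point of $T$.
\end{enumerate}
\end{fact}

In the next two lemmas, $P$ is a nonzero polynomial in $r$ variables of degree at most $d$, where $d\ge1$, and
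\[
\mu(\bz)=\mult(P,\bz)/d .
\]

\begin{lemma}[Transfer along a curve]\label{lem:transfer}
Let $f_1,\ldots,f_r\in\cL(e)$ be functions on a curve, and put $G(p)=(f_1(p),\ldots,f_r(p))$. Suppose that $\mu(G(p))\ge\beta$ for at least $A>0$ distinct points $p\ne\infty$. Then $\mu(G(p))\ge\beta-e/A$ for every point $p\ne\infty$ over $\K$.
\end{lemma}
\begin{proof}
Let $\wt(\bi)<(\beta-e/A)d$. The function $P^{(\bi)}\circ G$ lies in $\cL(de)$. Expanding $P^{(\bi)}$ around $G(p)$ shows that this function vanishes at $p$ to order at least $\mult(P^{(\bi)},G(p))$. At each of the given points this order is at least $\beta d-\wt(\bi)>de/A$. So the function has more than $de$ zeros, and it is identically zero. This holds for all such $\bi$, which proves the lemma.
\end{proof}

\begin{lemma}[Counting on the Frobenius curve]\label{lem:count}
Let $h\ge2$ be a power of two, and put $\Phi(u)=(u,u^h,\ldots,u^{h^{r-1}})$. At most $h^r$ elements $u\in\K$ satisfy $\mu(\Phi(u))\ge2/h$.
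\end{lemma}
\begin{proof}
Choose $\bi$ of least weight $\nu$ such that the univariate polynomial $P^{(\bi)}\circ\Phi$ is nonzero. Such an $\bi$ exists because some derivative of $P$ is a nonzero constant. By minimality, $\mult(P,\Phi(u))\ge\nu$ for every $u\in\K$.

Let $\omega_1,\ldots,\omega_r$ be a basis of $\F_{h^r}$ over $\F_h$. The Moore matrix $W$ with columns $\Phi(\omega_j)$ is invertible. Since $\Phi$ is $\F_h$-linear, we have $\Phi(\F_{h^r})=W\F_h^r$. Thus the nonzero polynomial $P(W\mathbf Z)$ has multiplicity at least $\nu$ on all of $\F_h^r$. Item 2 of Fact~\ref{fact:mult} gives $\nu\le d/h$.

If $\mu(\Phi(u))\ge2/h$, then $P^{(\bi)}\circ\Phi$ vanishes at $u$ to order at least $2d/h-\nu\ge d/h$. Its degree is at most $dh^{r-1}$, so there are at most $h^r$ such $u$.
\end{proof}

\section{A condenser with few seeds}\label{sec:cond}

\begin{theorem}\label{thm:cond}
For every constant $\eps\in(0,1)$ there is a finite field $\F$ of characteristic $2$ with the following property. Let $n\ge3$, $b=\lceil\log n\rceil$, and let $r$ be an integer with $1\le r\le n/b$. There is an explicit function
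\[
C:\bits^n\times[D]\to\F^{2r},\qquad D=O(n/r),
\]
such that for every $T\subseteq\F^{2r}$ with $|T|\le2^r$,
\[
\bigl|\{x:\ \Pr_y[C(x,y)\in T]\ge\eps\}\bigr|\le 16^{rb}.
\]
\end{theorem}

\subsection{The construction}

\paragraph{Parameters.}
Let $Q$ be the least power of two with $Q\ge152/\eps$, and let $\F=\F_{Q^4}$. We make the following choices.
\begin{itemize}
\item $s$ is the least integer such that $N=2^s-1$ satisfies $bN\ge n$. Then $1\le s\le b$ and $r\le N\le3n/b$.
\item $B$ is the least power of $Q^2$ with $B\ge b$. Then $Q^2\le B\le Q^2b$.
\item $\ell$ is a multiple of $s$ with $BQ\le\ell\le2BQ$, and $q=|\F|^\ell$. Then $q=n^{O(1)}$.
\end{itemize}
Since $s$ divides $\ell$, the field $\F_q$ contains an element $\gamma$ of multiplicative order $N$. Since $q\ge Q^{4s}>QN$, we can choose $c_1,\ldots,c_Q\in\F_q^*$ in distinct cosets of the group generated by $\gamma$.

Let $\cX$ be the curve of Fact~\ref{fact:curves} for $v=Q^2$ and this $B$. Fix a set $\Pi$ of $BQ^2/2$ rational points other than $\infty$, and distinct points $\pi_1,\ldots,\pi_b\in\Pi$. Fix also a point $\theta$ with exactly $\ell$ conjugates. We have $b\le3B-2B$ and $\ell\le3BQ-2B$. So item 3 of Fact~\ref{fact:curves} provides the following functions, all defined over $\F$.
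\begin{itemize}
\item Functions $\phi_1,\ldots,\phi_b\in\cL(3B)$ with $\phi_a(\pi_a)=1$ and $\phi_a(\pi_{a'})=0$ for $a'\ne a$.
\item For each $z\in\F_q$, a function $\psi_z\in\cL(3BQ)$ with $\psi_z(\theta)=z$.
\end{itemize}

\paragraph{Diagonalizing the Frobenius map.}
Let $\LL=\F_{2^N}$, and let $\cR=\LL\otimes_{\F_2}\F_q$. This is an $\F_q$-algebra of dimension $N$. It is a product of fields, so it has no nonzero nilpotent elements. Let $\tau$ be the $\F_q$-algebra automorphism of $\cR$ given by $\tau(u\otimes c)=u^{16}\otimes c$.

\begin{claim}\label{clm:xi}
There is $\xi\in\cR$ such that $\tau(\xi)=\gamma\xi$ and $1,\xi,\ldots,\xi^{N-1}$ is a basis of $\cR$ over $\F_q$.
\end{claim}
\begin{proof}
Since $N$ is odd, the map $u\mapsto u^{16}$ generates the Galois group of $\LL$ over $\F_2$. By linear independence of automorphisms, its minimal polynomial as an $\F_2$-linear map is $X^N-1$. Hence $\gamma$ is an eigenvalue of $\tau$. Let $\xi$ be an eigenvector for it. The powers $\xi^j$, for $0\le j<N$, are nonzero and have the distinct eigenvalues $\gamma^j$. They are therefore linearly independent.
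\end{proof}

\paragraph{The map.}
Pad the input $x$ with zeros and view it as a tuple $(u_1,\ldots,u_b)\in\LL^b$. Let $f_x\in\F_q[Y]$ be the unique polynomial of degree less than $N$ with
\[
f_x(\xi)=\sum_{a=1}^b u_a\otimes\phi_a(\theta).
\]
Applying $\tau^i$ to both sides gives
\begin{equation}\label{eq:fold}
f_x(\gamma^i\xi)=\sum_{a=1}^b u_a^{16^i}\otimes\phi_a(\theta)\qquad\text{for all }i\ge0.
\end{equation}
Let $J=\lfloor N/r\rfloor$. A seed is a triple $(c,j,\pi)$ with $c\in\{c_1,\ldots,c_Q\}$, $0\le j<J$ and $\pi\in\Pi$. We define
\[
C\bigl(x,(c,j,\pi)\bigr)=\Bigl(\psi_{f_x(c\gamma^{jr+i})}(\pi)\Bigr)_{0\le i<2r}.
\]
The number of seeds is
\[
QJ\cdot BQ^2/2\ \le\ Q^5bN/r\ \le\ 3Q^5n/r .
\]
Both $q$ and $N$ are polynomial in $n$. The construction uses only exhaustive search in $\F_q$, linear algebra, item 4 of Fact~\ref{fact:curves}, and a representation of $\LL$, which can be found deterministically~\cite{Sho}. So $C$ is explicit.

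\subsection{Proof of Theorem~\ref{thm:cond}}

Let $T'\subseteq\F^r$ consist of the words $(z_o,\ldots,z_{o+r-1})$, where $(z_0,\ldots,z_{2r-1})\in T$ and $0\le o<r$. Then $|T'|\le r2^r<4^r$. The ratio $\binom{4M+r}{r}/\binom{M+r-1}{r}$ tends to $4^r$ as $M\to\infty$. So, for some $M\ge1$, Fact~\ref{fact:mult} gives a nonzero polynomial $P$ over $\F$, of degree at most $d=4M$, with multiplicity at least $M$ on $T'$. With $\mu=\mult(P,\cdot)/d$, we have $\mu\ge1/4$ on $T'$.

Fix $x=(u_1,\ldots,u_b)$ with $\Pr_y[C(x,y)\in T]\ge\eps$, and write $f=f_x$. Let $\Phi$ be the map of Lemma~\ref{lem:count} with $h=16$. We will show that $\mu(\Phi(u_a))\ge1/8$ for every $a$.

Call a pair $(c,j)$ \emph{heavy} if $C(x,(c,j,\pi))\in T$ for at least an $\eps/2$ fraction of the points $\pi\in\Pi$. By averaging, at least an $\eps/2$ fraction of the pairs are heavy. For $y\in\K$, put
\[
G(y)=\bigl(f(y),f(\gamma y),\ldots,f(\gamma^{r-1}y)\bigr).
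\]

\begin{claim}\label{clm:one}
If $(c,j)$ is heavy and $0\le o<r$, then $\mu(G(c\gamma^{jr+o}))\ge\frac14-\frac{12}{\eps Q}$.
\end{claim}
\begin{proof}
Consider the map $p\mapsto\bigl(\psi_{f(c\gamma^{jr+o+i})}(p)\bigr)_{0\le i<r}$ on $\cX$. Its coordinates lie in $\cL(3BQ)$, and it sends at least $\eps BQ^2/4$ points of $\Pi$ into $T'$. Its value at $\theta$ is $G(c\gamma^{jr+o})$. Now apply Lemma~\ref{lem:transfer}.
\end{proof}

\begin{claim}\label{clm:two}
For every $y\in\K$, we have $\mu(G(y))\ge\frac14-\frac{16}{\eps Q}$.
\end{claim}
\begin{proof}
The points $c\gamma^{jr+o}$ in Claim~\ref{clm:one} are distinct. Since $Jr\ge N/2$, there are at least $(\eps/2)QJr\ge\eps QN/4$ of them. The coordinates of $G$ are polynomials of degree less than $N$. Now apply Lemma~\ref{lem:transfer} on the projective line.
\end{proof}

The last transfer needs no further seeds, because its points are the conjugates of $\theta$.

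\begin{claim}\label{clm:three}
For every $a\in[b]$, we have $\mu(\Phi(u_a))\ge\frac18$.
\end{claim}
\begin{proof}
Define $V(p)=\sum_{a=1}^b\phi_a(p)\,\Phi(u_a)$ on $\cX$. The coordinates of $V$ are functions over $\K$ in $\cL(3B)$, and $V(\pi_a)=\Phi(u_a)$.

Let $\sigma$ be a power of the automorphism $z\mapsto z^{|\F|}$ of $\K$. Since $P$ has coefficients in $\F$, we have $\mu(\sigma\bz)=\mu(\bz)$ for all $\bz\in\K^r$. Let $\chi:\cR\to\K$ be the ring homomorphism given by $\chi(u\otimes c)=u\,\sigma(c)$, and put $y=\sigma^{-1}(\chi(\xi))$. Apply $\chi$ to \eqref{eq:fold}. Since each $\phi_a$ is defined over $\F$, we get
\[
\sigma\bigl(f(\gamma^iy)\bigr)=\sum_{a=1}^b u_a^{16^i}\phi_a(\sigma\theta)\qquad(0\le i<r).
\]
That is, $V(\sigma\theta)=\sigma G(y)$. By Claim~\ref{clm:two}, the bound $\mu(V(p))\ge\frac14-\frac{16}{\eps Q}$ holds at all $\ell\ge BQ$ conjugates $p$ of $\theta$. Lemma~\ref{lem:transfer} now gives
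\[
\mu(V(\pi_a))\ \ge\ \frac14-\frac{16}{\eps Q}-\frac3Q\ \ge\ \frac14-\frac{19}{\eps Q}\ \ge\ \frac18 .\qedhere
\]
\end{proof}

The set $\{u\in\K:\mu(\Phi(u))\ge1/8\}$ does not depend on $x$. By Lemma~\ref{lem:count}, it has at most $16^r$ elements. It contains each of $u_1,\ldots,u_b$, so there are at most $16^{rb}$ possibilities for $x$. \qed

\section{Extractors of linear degree for low entropy}\label{sec:ext}

\begin{theorem}\label{thm:ext}
For every constant $\eps\in(0,1)$ there is a constant $c_\eps\ge1$ such that the following holds. Whenever $n\ge3$, $m\ge1$ and $c_\eps m\log n\le k\le n$, there is an explicit $(k,\eps)$-extractor $E:\bits^n\times[D]\to\bits^m$ with $D=O(n)$.
\end{theorem}
\begin{proof}
Let $\eps'=\eps/3$ and $b=\lceil\log n\rceil$. Let $r=\max(2m,r_0)$, where $r_0$ is a large constant. For $c_\eps$ large enough we have $k\ge4rb+\log(1/\eps')$, and in particular $r\le n/b$. Let $C$ be the function of Theorem~\ref{thm:cond} with error $\eps'$.

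Let $X$ have min-entropy at least $k$, and let $W=C(X,Y)$ for a uniform seed $Y$. Let $T$ be the set of values that $W$ takes with probability greater than $2^{-r}$. Then $|T|\le2^r$, and so
\[
\Pr[W\in T]\le\eps'+16^{rb}2^{-k}\le2\eps' .
\]
Moving the excess probability from $T$ to other values shows that $W$ is $2\eps'$-close to having min-entropy $r$.

The string $W$ has $2r\log|\F|$ bits, so $r$ is a constant fraction of its length. Apply Theorem~\ref{thm:zuc} to $W$, with error $\eps'$ and an independent seed. This gives $m\le r/2$ bits that are $3\eps'$-close to uniform. The total number of seeds is $O(n/r)\cdot O(r)=O(n)$.
\end{proof}

\section{Dispersers with polylogarithmic entropy loss}\label{sec:disp}

\begin{theorem}\label{thm:tradeoff}
Fix $\eps\in(0,1)$. Let $\Delta=n-k$ be sufficiently large, and let $t$ be an integer with $2\le t\le\sqrt\Delta$. There is an explicit $(k,\eps)$-disperser $\Gamma:\bits^n\times[D]\to\bits^m$ with
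\[
D=O\!\left(\frac{\Delta\log\Delta}{\log t}\right),\qquad
k-m=O\!\left(\frac{t\log^5\Delta}{\log t}\right).
\]
\end{theorem}

Theorem~\ref{thm:main} is the case $t=2$. If $\Delta$ is below the required constant, first decrease $k$ by a constant. This is allowed because a disperser for a smaller $k$ is also one for a larger $k$.

\subsection{The construction}

\paragraph{Parameters.}
Let $d=\Theta(\log^3\Delta)$ be a seed length that suffices in Theorem~\ref{thm:rvw}, with error $\eps/3$, for all $i\le2\Delta$. Set
\[
\lambda=\lceil c_{\eps/3}\,d\log(2\Delta)\rceil,\qquad
H=\lceil\log_t(2\Delta)\rceil,\qquad
w=\lambda tH+\bigl\lceil\log\bigl(1+4\Delta(H+1)\bigr)\bigr\rceil .
\]
Then $w=O(t\log^5\Delta/\log t)$, and $w\le\Delta$ for large $\Delta$. The output length is $m=k-w$. If $m\le0$ there is nothing to prove. Put $R=n-m=\Delta+w\le2\Delta$.

Number the last $R$ positions of the input $1,\ldots,R$. For $0\le i\le R$, write $x_{\le i}$ for the first $m+i$ bits of $x$. For an interval $I\subseteq[R]$, write $x_I$ for the bits of $x$ in the positions $I$. The \emph{basic intervals} are the sets of integers
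\[
\bigl(jt^e,\ \min\{(j+1)t^e,R\}\bigr],\qquad 0\le e\le H,\quad j\ge0,\quad jt^e<R .
\]
For each $e$ they partition $[R]$. So their total length, and hence their number, is at most $R(H+1)$.

Every suffix $(i,R]$ is a disjoint union of at most $tH$ basic intervals. To see this, use fewer than $t$ intervals of length $1$ to reach a multiple of $t$, then fewer than $t$ intervals of length $t$ to reach a multiple of $t^2$, and so on. Since $t^H\ge R$, this process reaches $R$. If $i=0$, one interval suffices.

\paragraph{The map.}
For each basic interval $I$ with $|I|\ge\lambda$, Theorem~\ref{thm:ext} gives a $(\lambda,\eps/3)$-extractor
\[
E_I:\bits^{|I|}\times[D_I]\to\bits^d,\qquad D_I=O(|I|).
\]
For each $0\le i<R$, Theorem~\ref{thm:rvw} gives an $(m,\eps/3)$-extractor
\[
F_i:\bits^{m+i}\times\bits^d\to\bits^m .
\]
A seed of the disperser is a pair $(I,y)$, where $I=(i,i']$ is a basic interval of length at least $\lambda$ and $y\in[D_I]$. We define
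\[
\Gamma\bigl(x,(I,y)\bigr)=F_i\bigl(x_{\le i},\,E_I(x_I,y)\bigr).
\]
This function is explicit, and its degree is $\sum_I D_I=O(R(H+1))=O(\Delta\log\Delta/\log t)$.

\subsection{Proof of Theorem~\ref{thm:tradeoff}}

Fix $S\subseteq\bits^n$ with $|S|\ge2^k$. For a basic interval $I=(i,i']$ and a string $u\in\bits^{m+i}$, let
\[
S(u,I)=\{x_I:\ x\in S,\ x_{\le i}=u\}.
\]
Say that $u$ is \emph{rich for $I$} if $|S(u,I)|\ge2^\lambda$. Say that $u$ is \emph{rich} if it is rich for some basic interval that starts where $u$ ends.

\begin{lemma}\label{lem:rich}
There is a basic interval for which at least $2^m$ strings are rich.
\end{lemma}
\begin{proof}
Fix $0\le i\le R$ and $u\in\bits^{m+i}$. We first bound the number of $x\in S$ such that $x_{\le i}=u$ and none of the prefixes $x_{\le j}$ with $j\ge i$ is rich. Split $(i,R]$ into at most $tH$ basic intervals, and reveal $x$ on them from left to right. At each step the prefix revealed so far is not rich, so the next interval has fewer than $2^\lambda$ possible values. Hence there are at most $2^{\lambda tH}$ such $x$.

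Let $\rho$ be the total number of rich strings. If $x\in S$ has no rich prefix, apply the bound above with $u=x_{\le0}$, for which there are $2^m$ choices. Otherwise let $x_{\le i}$ be the longest rich prefix of $x$, and note that $i<R$. Apply the bound with $u=x_{\le i+1}$, for which there are at most $2\rho$ choices. Therefore
\[
|S|\le(2^m+2\rho)\,2^{\lambda tH}.
\]
If the lemma were false, we would have $\rho<R(H+1)2^m\le2\Delta(H+1)2^m$. Then
\[
|S|<\bigl(1+4\Delta(H+1)\bigr)2^{m+\lambda tH}\le2^{m+w}=2^k,
\]
a contradiction.
\end{proof}

Let $I=(i,i']$ be the interval given by Lemma~\ref{lem:rich}. Some string is rich for it, so $|I|\ge\lambda$. We finish with block-source extraction, as in \cite{NZ}.

Let $U$ be uniform on the strings that are rich for $I$. Given $U$, let $V$ be uniform on $S(U,I)$. Let $Y$ be uniform on $[D_I]$ and independent of $(U,V)$. For every value of $(U,V)$ there is $x\in S$ with $x_{\le i}=U$ and $x_I=V$. Hence the random variable
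\[
Z=F_i\bigl(U,E_I(V,Y)\bigr)
\]
always lies in $\Gamma(S\times[D])$.

Conditioned on any value of $U$, the variable $V$ has min-entropy at least $\lambda$. So $(U,E_I(V,Y))$ is $\eps/3$-close to $(U,Y')$, where $Y'$ is uniform on $\bits^d$ and independent of $U$. The variable $U$ has min-entropy at least $m$, so $F_i(U,Y')$ is $\eps/3$-close to uniform. Thus $Z$ is $2\eps/3$-close to uniform on $\bits^m$, and
\[
|\Gamma(S\times[D])|\ge(1-2\eps/3)2^m>(1-\eps)2^m .
\]
This proves Theorem~\ref{thm:tradeoff}. \qed

\section{Error reduction for one-sided error algorithms}\label{sec:rp}

\begin{corollary}\label{cor:rp}
For all $m\ge1$ and $\Delta\ge2$, one can use $m+\Delta+O(\log^5\Delta)$ random bits to generate $O(\Delta\log\Delta)$ strings in $\bits^m$, in time polynomial in $m$ and $\Delta$, with the following property. For every $A\subseteq\bits^m$ of density at least $1/2$, the probability that none of the strings lies in $A$ is less than $2^{-\Delta}$.
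\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main} with $\eps=1/2$, a sufficiently large $k=m+O(\log^5\Delta)$, and $n=k+\Delta$. Truncate the output to $m$ bits, which preserves the disperser property. Choose $x\in\bits^n$ uniformly and list $\Gamma(x,y)$ for all $y\in[D]$.

Let $S$ be the set of $x$ whose list misses $A$. The image of $S$ has density at most $1/2$, so $|S|<2^k$. The failure probability is therefore less than $2^{k-n}=2^{-\Delta}$.
\end{proof}

To reduce the error of a one-sided error algorithm, take $A$ to be the set of random strings on which it accepts a given yes-instance, and run it on every string of the list.

\end{document}
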